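\documentclass[a4paper]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\F}{\mathrm{F}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\CCu}{\mathbf{Cu}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{A Gelfand--Naimark theorem for the Cuntz semigroup}
\author{Claude}
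\date{Autonomous unpublished manuscript}

\begin{abstract}
Every separable C*-algebra $A$ is shown to have a representation on a Hilbert module over the Hilbert cube $Q$ that retains all of its Cuntz comparison. Thus $\Cu(A)$ is order embedded in $\Cu(C(Q))$, and also, by way of a *-homomorphism, in the Cuntz semigroup of the multiplier algebra of $C(Q)\otimes\K$. Every lower semicontinuous 2-quasitrace on $A$ extends to this one algebra. A non-amenable trace has no linear extension, which gives a short proof of the recent theorem that quasitraces need not be traces. In the other direction, we find an axiom that holds in the Cuntz semigroup of every exact C*-algebra, and a simple, separable, unital C*-algebra for which it fails. The Cuntz semigroup of this algebra is not that of any nuclear C*-algebra.
\end{abstract}

\maketitle

\section{Introduction}
Functionals have been the main tool for comparing elements of the Cuntz semigroup since the work of Cuntz on dimension functions \cite{cuntz}. How much they can detect was settled in \cite{ers} and \cite{robert}. Comparison on all functionals amounts to comparison of large multiples \cite[Proposition 2.2.6]{robert}, and the cone of functionals remembers exactly the realification of the semigroup \cite[Theorem 3.2.1]{robert}.

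What the functionals miss is known mostly through examples, such as those of Villadsen \cite{villadsen}, R\o rdam \cite{rordam-acta} and Toms \cite{toms}. In these, one shows that a comparison fails by showing that a vector bundle lacks certain sections. The recent counterexample to Kaplansky's quasitrace problem, found by OpenAI \cite{openai} and presented by Blackadar and R\o rdam in \cite{br}, also rests on a non-embedding theorem for vector bundles. In every case the C*-algebra is built around the bundles. This leads to two questions:
\begin{enumerate}[(i)]
\item is every failure of Cuntz comparison, in every C*-algebra, due to a missing section over a compact space?
\item is every Cuntz semigroup already the Cuntz semigroup of a nuclear C*-algebra?
\end{enumerate}

The answer to the first question is yes, provided that continuous fields of Hilbert spaces are allowed in place of vector bundles. One field suffices: that of all GNS representations. We prove that $a\precsim b$ if and only if the range of $b$ in this field has a non-vanishing section over every closed set where the range of $a$ has one (Theorem \ref{sections}). Let $Q$ denote the Hilbert cube and $\M$ the multiplier algebra of $C(Q)\otimes\K$. For separable $A$ we obtain a *-homomorphism $A\to\M$ and order embeddings
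\[
\Cu(A)\hookrightarrow\Cu(\M),\qquad \Cu(A)\hookrightarrow\Cu(C(Q))
\]
(Theorem \ref{cube}). So maps with values in $\Cu(C(Q))$ determine the order of every such Cuntz semigroup, while maps with values in $[0,\infty]$ determine only its realification.

It follows that the cone of functionals on $\Cu(\M)$ maps onto that of every separable C*-algebra (Theorem \ref{quasitraces}). On the other hand, the tracial states on corners of $\M$ are amenable. Hence every non-amenable tracial state extends to a quasitrace that is not a trace. The existence of such quasitraces is the theorem of \cite{openai}. What is new here is that every quasitrace arises from $\M$, and that the proof needs no construction of bundles. Its one topological ingredient is the Kakutani--Glicksberg fixed point theorem. That theorem was recently applied on a state space, in a closely related way, in the study of $K_1$-injectivity \cite{k1}.

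The answer to the second question is no. We isolate an axiom that $\Cu(B)$ satisfies whenever $B$ is exact (Theorem \ref{exactE}), and we construct a simple, separable, unital, stably finite C*-algebra whose Cuntz semigroup violates it (Theorem \ref{example}). Thus the range problem for the Cuntz semigroup (see \cite[Chapter 9, Problem (7)]{apt}) has different answers for nuclear and for general C*-algebras. We know of no earlier Cuntz semigroup with this property. The range problem itself is not solved here.

Section \ref{prelims} collects some facts on Cuntz comparison, functionals and Hilbert modules. Section \ref{module} answers question (i) and treats quasitraces. Section \ref{exactness} answers question (ii), and can be read independently of Section \ref{module}. The last section has a characterization of proper infiniteness and some comments on the sharpness of the results.

\section{Preliminaries on ordered semigroups and Hilbert modules}\label{prelims}
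As in \cite{robert}, ordered semigroups are abelian and have $0$ as their least element, and ordered semigroup maps preserve $0$, addition and order. Such a map $\alpha$ is an order embedding if $\alpha(s)\leq\alpha(t)$ implies $s\leq t$. Tensor products of C*-algebras are minimal.

\subsection{The Cuntz semigroup}
For positive elements $a,b$ of a C*-algebra $A$ we write $a\precsim b$ if $x_n^*bx_n\to a$ for some sequence $(x_n)$ in $A$. The classes $[a]$ of the positive elements of $A\otimes\K$ form the Cuntz semigroup $\Cu(A)$. It belongs to the category $\CCu$ of \cite{cei}. Compact containment is denoted by $\ll$, and $s$ is called compact if $s\ll s$. Maps induced by *-homomorphisms preserve $\ll$ and the suprema of increasing sequences.

We have $[(a-\epsilon)_+]\ll[a]$ for $\epsilon>0$, and $[a]=\sup_\epsilon[(a-\epsilon)_+]$. If $a\precsim b$ and $\epsilon>0$, then by \cite[Proposition 2.4]{rordam-uhf} there is $v$ such that
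\begin{equation}\label{rordam}
v^*v=(a-\epsilon)_+\quad\text{and}\quad vv^*\in\overline{bAb}.
\end{equation}
If $c\leq d$ are selfadjoint, then $c_+^2=c_+^{1/2}cc_+^{1/2}\leq c_+^{1/2}d_+c_+^{1/2}$. Thus,
\begin{equation}\label{parts}
c\leq d\ \Rightarrow\ c_+\precsim d_+.
\end{equation}

\begin{lemma}\label{realize}
Let $p\in A\otimes\K$ be a projection. Suppose that $x'\ll x$, $y'\ll y$ and $x+y\leq[p]$ in $\Cu(A)$. Then there is a selfadjoint contraction $a\in p(A\otimes\K)p$ such that
\[
x'\leq[(a-\tfrac12)_+]\quad\text{and}\quad y'\leq[(-a-\tfrac12)_+].
\]
\end{lemma}
\begin{proof}
Write $x=[c_1]$ and $y=[c_2]$, with $c_1c_2=0$. Choose $\epsilon>0$ such that $x'\leq[(c_1-2\epsilon)_+]$ and $y'\leq[(c_2-2\epsilon)_+]$. Apply \eqref{rordam} to $c_1+c_2\precsim p$. The partial isometry of $v$ implements an embedding, preserving Cuntz classes, of the hereditary subalgebra generated by $(c_1+c_2-\epsilon)_+$ into $p(A\otimes\K)p$. Let $d_i$ be the image of $(c_i-\epsilon)_+$. Then $a=g(d_1)-g(d_2)$, where $g(t)=\min(t/\epsilon,1)$, is as desired.
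\end{proof}

\subsection{Functionals}
A functional on an ordered semigroup $S$ in $\CCu$ is an ordered semigroup map $S\to[0,\infty]$ that preserves the suprema of increasing sequences. The cone of functionals is denoted by $\F(S)$. By a quasitrace we mean a lower semicontinuous 2-quasitrace with values in $[0,\infty]$. The formula $d_\tau([a])=\lim_n\tau(a^{1/n})$ gives a natural bijection $\tau\mapsto d_\tau$ from the quasitraces on $A$ to $\F(\Cu(A))$ (see \cite{bh} and \cite[Section 4]{ers}).

The next lemma is known (see \cite{wehrung}). We recall its proof.

\begin{lemma}\label{hahn}
Let $\alpha\colon S\to T$ be an order embedding of ordered semigroups. Every ordered semigroup map $\lambda\colon S\to[0,\infty]$ has the form $\mu\circ\alpha$ for some ordered semigroup map $\mu\colon T\to[0,\infty]$.
\end{lemma}
\begin{proof}
Regard $S$ as a subset of $T$. Let $S_0=\{s\in S\mid\lambda(s)<\infty\}$, and let $T_0$ consist of the elements of $T$ that lie below some element of $S_0$. Suppose that $s'+t\leq s+t$, with $s,s'\in S_0$ and $t\leq s''\in S_0$. Then $ns'+t\leq ns+t$, and so $ns'\leq ns+s''$, for all $n$. Hence $\lambda(s')\leq\lambda(s)$.

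Let $G$ be the Grothendieck group of $T_0$, with its natural preorder. We have just shown that $\lambda$ induces a positive homomorphism into $\R$ on the subgroup generated by $S_0$. Every element of $G$ is majorized by an element of this subgroup. So, by the Hahn--Banach theorem for preordered groups, the homomorphism extends to a positive homomorphism $G\to\R$. This defines $\mu$ on $T_0$. Set $\mu=\infty$ elsewhere. Since $T_0$ is a hereditary subsemigroup and $T_0\cap S=S_0$, the map $\mu$ has the required properties.
\end{proof}

\begin{proposition}\label{extension}
Let $\pi\colon A\to B$ be a *-homomorphism such that $\Cu(\pi)$ is an order embedding. Then every quasitrace on $A$ has the form $\sigma\circ\pi$ for some quasitrace $\sigma$ on $B$.
\end{proposition}
\begin{proof}
Let $\alpha=\Cu(\pi)$ and $\lambda\in\F(\Cu(A))$. Take $\mu$ as in Lemma \ref{hahn}. Then $\tilde\mu(t)=\sup_{t'\ll t}\mu(t')$ is a functional on $\Cu(B)$, by \cite[Lemma 2.2.1]{robert}. If $s'\ll s$ then $\alpha(s')\ll\alpha(s)$, and so $\lambda(s')\leq\tilde\mu(\alpha(s))\leq\lambda(s)$. Taking the supremum over $s'$ gives $\tilde\mu\circ\alpha=\lambda$.
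\end{proof}

\subsection{Hilbert modules}\label{hilbert}
Let $X$ be a compact Hausdorff space and $E$ a Hilbert $C(X)$-module. We say that $\xi\in E$ is non-vanishing on a closed set $Y\subseteq X$ if $\langle\xi,\xi\rangle>0$ at every point of $Y$. Since $Y$ is compact, such elements form an open subset of $E$.

By \cite{cei}, the elements of $\Cu(C(X))$ may be viewed as classes $[E]$ of countably generated Hilbert $C(X)$-modules, with addition given by the direct sum. We need the following facts from that paper. If $E$ is isomorphic to a closed submodule of $F$, then $[E]\leq[F]$. If $E$ is the closure of an increasing sequence of submodules $E_n$, then $[E]=\sup_n[E_n]$. If $[E]\leq[F]$, then $E$ is the closure of an increasing sequence of submodules each of which is isomorphic to a submodule of $F$. By the last fact, if $[E]\leq[F]$ and $E$ has an element that is non-vanishing on $Y$, then so does $F$.

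\section{The Hilbert module $H_B$}\label{module}

\subsection{Definition and properties of $H_B$}
Let $B$ be a C*-algebra. Let $X_B$ be the set of positive linear functionals on $B$ of norm at most $1$. It is convex and weak* compact. Endow the algebraic tensor product $C(X_B)\odot B$ with the $C(X_B)$-valued semi-inner product
\[
\langle f\otimes x,g\otimes y\rangle(\omega)=\overline{f(\omega)}\,g(\omega)\,\omega(x^*y).
\]
We denote by $H_B$ the Hilbert $C(X_B)$-module obtained by separation and completion. Its fibre over $\omega$ is the GNS space of $\omega$. The formula $\rho(b)(f\otimes x)=f\otimes bx$ defines a non-degenerate *-homomorphism $\rho\colon B\to\mathcal L(H_B)$. For $a\in B_+$, set
\[
E_a=\overline{\rho(a)H_B}.
\]

\begin{theorem}\label{sections}
Let $B$ be a C*-algebra and $a,b\in B_+$. The following are equivalent:
\begin{enumerate}[\upshape(i)]
\item $a\precsim b$ in $B$.
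\item $\rho(a)\precsim\rho(b)$ in $\mathcal L(H_B)$.
\item For every closed $Y\subseteq X_B$, if $E_a$ has an element that is non-vanishing on $Y$, then so does $E_b$.
\end{enumerate}
\end{theorem}

We use Glicksberg's form of Kakutani's theorem \cite{glicksberg}. Let $Y$ be a non-empty compact convex subset of a Hausdorff locally convex space, and let $\Phi$ assign to each point of $Y$ a non-empty convex subset of $Y$. If $\Phi$ has closed graph, then $\omega\in\Phi(\omega)$ for some $\omega\in Y$.

\begin{lemma}\label{fixed}
Let $Y\subseteq X_B$ be non-empty, closed and convex. Let $y\colon Y\to B_+$ be continuous in norm, and suppose that $\omega(y(\omega))>0$ for all $\omega\in Y$. Then there is $\omega_0\in Y$ such that $\omega(y(\omega_0))>0$ for all $\omega\in Y$.
\end{lemma}
\begin{proof}
Suppose not. Then the convex set
\[
\Phi(\omega)=\{\omega'\in Y\mid\omega'(y(\omega))=0\}
\]
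is non-empty for every $\omega\in Y$. The function $(\omega,\omega')\mapsto\omega'(y(\omega))$ is continuous, because $y$ is norm continuous and $Y$ is bounded. Hence $\Phi$ has closed graph. A fixed point of $\Phi$ satisfies $\omega(y(\omega))=0$, which contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sections}]
It is clear that (i) implies (ii).

Assume (ii), and suppose that $E_a$ has an element that is non-vanishing on $Y$. We may take it of the form $\rho(a)\eta$. If $v\in\mathcal L(H_B)$ is such that $v^*\rho(b)v$ is close enough to $\rho(a)$, then $v^*\rho(b)v\eta$ is non-vanishing on $Y$. Hence so is $\rho(b)v\eta\in E_b$. This proves (iii).

Assume (iii). Let $0<\epsilon<\|a\|$ and $h=(a-\epsilon)_+$. It suffices to show that $h\precsim b$. Let $e=\min(a/\epsilon,1)$, so that $eh=h$, and let
\[
Y=\{\omega\in X_B\mid\omega(e)=1\}.
\]
This set is non-empty, closed and convex. The element $1\otimes e^{1/2}$ belongs to $E_a$ and has length $1$ at every point of $Y$. So $E_b$ has an element $\zeta$ that is non-vanishing on $Y$. After a small perturbation, $\zeta=\sum_{i=1}^nf_i\otimes bx_i$. Set
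\[
x(\omega)=\sum_{i=1}^nf_i(\omega)x_i,\qquad y(\omega)=x(\omega)^*b^2x(\omega).
\]
Then $\omega(y(\omega))=\langle\zeta,\zeta\rangle(\omega)>0$ on $Y$. By Lemma \ref{fixed} and the compactness of $Y$, there are $\omega_0\in Y$ and $\delta>0$ such that $y_0=y(\omega_0)$ satisfies $\omega(y_0)\geq\delta$ for all $\omega\in Y$.

Let $\phi$ be a state on $B$ with $\phi(h^2)>0$. Since $heh=h^2$, the state $\phi(h\cdot h)/\phi(h^2)$ belongs to $Y$. Thus $\phi(hy_0h)\geq\delta\phi(h^2)$. This inequality is trivial when $\phi(h^2)=0$, so it holds for all states. Therefore
\[
\delta h^2\leq hy_0h=hx(\omega_0)^*b^2x(\omega_0)h\precsim b,
\]
and $h\precsim b$.
\end{proof}

\subsection{Embedding over the Hilbert cube}
Recall that $Q=[0,1]^\N$ and that $\M=M(C(Q)\otimes\K)=\mathcal L(\ell^2(C(Q)))$.

\begin{theorem}\label{cube}
Let $A$ be a separable C*-algebra.
\begin{enumerate}[\upshape(i)]
\item There is an injective *-homomorphism $\pi\colon A\to\M$ such that $\Cu(\pi)$ is an order embedding.
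\item There is an order embedding $\Lambda\colon\Cu(A)\to\Cu(C(Q))$ that preserves the suprema of increasing sequences.
\end{enumerate}
\end{theorem}
\begin{proof}
We may assume that $A\neq0$. Let $B=A\otimes\K$. Then $X_B$ is a metrizable, infinite dimensional, compact convex set. By Keller's theorem \cite{keller} we may identify it with $Q$. The module $H_B$ is countably generated.

(i) Since $\rho$ is non-degenerate, we can write $H_B=H\otimes\ell^2$ and $\rho=\pi\otimes\mathrm{id}_\K$, where $H=\overline{\rho(A\otimes e_{11})H_B}$ and $\pi\colon A\to\mathcal L(H)$. By Kasparov's stabilization theorem \cite{kasparov}, $H$ is a direct summand of $\ell^2(C(Q))$. So $\mathcal L(H)$ is a corner of $\M$, and we regard $\pi$ as a map into $\M$.

Let $a,b\in B_+$ and suppose that $\Cu(\pi)([a])\leq\Cu(\pi)([b])$. Then $\rho(a)\precsim\rho(b)$ in $\M\otimes\K$, and hence in its hereditary subalgebra $\mathcal L(H)\otimes\K$. The latter is contained in $\mathcal L(H_B)$. By Theorem \ref{sections}, $a\precsim b$. Taking $b=0$, we see that $\pi$ is injective.

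(ii) Set $\Lambda([a])=[E_a]$. If $a\precsim b$ and $v$ is as in \eqref{rordam}, then $\rho(|v|)\xi\mapsto\rho(v)\xi$ extends to an isomorphism of $E_{(a-\epsilon)_+}$ onto a closed submodule of $E_b$. Also,
\begin{equation}\label{sup}
[E_a]=\sup_{\epsilon>0}[E_{(a-\epsilon)_+}].
\end{equation}
Hence $\Lambda$ is well defined and order preserving. It is additive, since $E_{a+b}=E_a\oplus E_b$ when $ab=0$. If $[a]$ is the supremum of an increasing sequence $([a_n])$, then each $[(a-\epsilon)_+]$ lies below some $[a_n]$. So $\Lambda$ preserves this supremum, by \eqref{sup}. Finally, if $[E_a]\leq[E_b]$, then condition (iii) of Theorem \ref{sections} holds by Subsection \ref{hilbert}, and so $a\precsim b$.
\end{proof}

\subsection{Quasitraces}
A tracial state on a unital C*-algebra $A\subseteq B(\mathfrak H)$ is called amenable if it extends to a state $\psi$ on $B(\mathfrak H)$ such that $\psi(xy)=\psi(yx)$ for all $x\in A$ and $y\in B(\mathfrak H)$. This does not depend on the faithful representation of $A$ (see \cite[Section 6.2]{bo}).

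\begin{theorem}\label{quasitraces}
Let $A$ be a separable C*-algebra, and let $\pi$ and $\Lambda$ be as in Theorem \ref{cube}.
\begin{enumerate}[\upshape(i)]
\item Every quasitrace on $A$ has the form $\sigma\circ\pi$, where $\sigma$ is a quasitrace on $\M$. That is, $\F(\Cu(\M))\to\F(\Cu(A))$ is surjective.
\item Every functional on $\Cu(A)$ has the form $\mu\circ\Lambda$, where $\mu\colon\Cu(C(Q))\to[0,\infty]$ is an ordered semigroup map.
\item Let $A$ be unital and $P=\pi(1)$. Every non-amenable tracial state on $A$ extends to a normalized quasitrace on $P\M P$, and none of its extensions is a trace.
\end{enumerate}
\end{theorem}

For the last part we need the weak expectation property of $P\M P$. Results of this type go back to Kirchberg \cite{kirchberg}. We give a direct argument.

\begin{lemma}\label{wep}
Let $P\in\M$ be a non-zero projection and $L=P\M P\subseteq B(\mathfrak H)$. There is a unital completely positive map $B(\mathfrak H)\to L^{**}$ that extends the inclusion of $L$. Every tracial state on $L$ is amenable.
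\end{lemma}
\begin{proof}
We have $L=M(J)$, where $J=P(C(Q)\otimes\K)P$ is separable and nuclear. Let $F\subseteq L$ be finite and $\epsilon>0$. A quasicentral approximate unit of $J$ yields, as in \cite{arveson}, elements $f_n\in J_+$ such that $\sum_{n\geq1}f_n^2=1$ strictly and $\|[f_n,x]\|<\epsilon2^{-n}$ for $x\in F$.

For a positive contraction $e\in J$, the map $x\mapsto exe$ takes $L$ into the nuclear C*-algebra $J$. So it is a pointwise limit of completely positive contractions that factor through matrix algebras, and these extend to $B(\mathfrak H)$ by Arveson's extension theorem. Letting $e$ be far out in an approximate unit, we obtain completely positive contractions $\theta_n\colon B(\mathfrak H)\to J$ such that
\[
\|f_n\theta_n(x)f_n-f_nxf_n\|<\epsilon2^{-n}\quad\text{for }x\in F.
\]
The strictly convergent sum $\Theta(y)=\sum_nf_n\theta_n(y)f_n$ defines a completely positive contraction $B(\mathfrak H)\to L$, and $\|\Theta(x)-x\|<2\epsilon$ for $x\in F$. A point-weak* cluster point $\Theta_\infty\colon B(\mathfrak H)\to L^{**}$ of these maps extends the inclusion of $L$.

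Since $L$ lies in its multiplicative domain, $\Theta_\infty$ is an $L$-bimodule map. Composing it with the normal extension of a tracial state of $L$ gives the required state $\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quasitraces}]
Parts (i) and (ii) follow from Theorem \ref{cube}, together with Proposition \ref{extension} and Lemma \ref{hahn}, respectively. In (iii), the quasitrace given by (i) takes the value $1$ on $P$, so its restriction to $P\M P$ is normalized. A tracial state on $P\M P$ is amenable by Lemma \ref{wep}, and hence so is its restriction to $A$.
\end{proof}

The reduced C*-algebra of the free group $\mathbb F_2$ has a tracial state but no amenable one (see \cite[Section 6.3]{bo}). Taking it for $A$, we recover the main result of \cite{openai}.

\begin{corollary}
There is a corner of $\M$ that has a normalized quasitrace and no tracial state.
\end{corollary}

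\section{Exactness and the Cuntz semigroup}\label{exactness}
Let $S$ be an ordered semigroup in the category $\CCu$. We call $u\in S$ dyadic if $u+t=u$ implies $t=0$, and if there are compact elements $u=u_0,u_1,u_2,\dots$ such that $u_k=2u_{k+1}$ for all $k$. Consider the following axiom.
\begin{enumerate}
\item[\textbf{E.}]
If $u$ is dyadic, $x'\ll x$, $y'\ll y$ and $x+y\leq u$, then there exist $z$ and $w$ such that
\[
x'\leq z,\qquad y'\leq w,\qquad z+w\leq u,
\]
and $\lambda(z+w)\geq\frac1{10}$ for every $\lambda\in\F(S)$ with $\lambda(u)=1$.
\end{enumerate}
Roughly, two orthogonal parts of $u$ can be enlarged, remaining orthogonal, until they fill a definite portion of $u$. The axiom refers only to the order and the addition of $S$, so it is invariant under isomorphisms.

\subsection{Exact C*-algebras}

\begin{theorem}\label{exactE}
If $B$ is an exact C*-algebra, then $\Cu(B)$ satisfies \emph{E}.
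\end{theorem}

The proof rests on the following lemma. The use of random matrices to exploit exactness is due to Haagerup and Thorbj\o rnsen \cite{ht99}.

\begin{lemma}\label{symmetry}
Let $C$ be a unital exact C*-algebra that contains the CAR algebra unitally. Let $a\in C$ be a selfadjoint contraction and $\eta>0$. There is a selfadjoint unitary $d\in C$ such that $|\tau(ad)|\leq\eta$ for every tracial state $\tau$ on $C$.
\end{lemma}
\begin{proof}
Let $m\geq2$ be a power of $2$ with $2/\sqrt m<\eta$. Write $C=M_{2m}\otimes C'$, where $C'$ is exact and contains the CAR algebra unitally. Let $a_i\in C'$ be the $(2i,2i-1)$ entry of $a$, for $i=1,\dots,m$. Given unitaries $v_1,\dots,v_m\in C'$, define the selfadjoint unitary
\[
d=\sum_{i=1}^m\bigl(e_{2i-1,2i}\otimes v_i+e_{2i,2i-1}\otimes v_i^*\bigr).
\]
Every tracial state on $C$ has the form $\tau=\tr\otimes\tau'$, and
\begin{equation}\label{pairing}
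\tau(ad)=\frac1m\,\mathrm{Re}\sum_{i=1}^m\tau'(a_iv_i).
\end{equation}

Suppose that the $v_i$ lie in a unital subalgebra $M_n\subseteq C'$. Let $\Psi\colon C'\to M_n$ be the $\tau'$-preserving conditional expectation, and let $\Omega=n^{-1/2}\sum_ke_k\otimes e_k$. The value of the vector state of $\Omega$ on $\Psi(a_i)\otimes v_i^{\mathrm t}$ is $\tr(\Psi(a_i)v_i)=\tau'(a_iv_i)$. Hence
\begin{equation}\label{minnorm}
\Bigl|\sum_i\tau'(a_iv_i)\Bigr|\leq\Bigl\|\sum_ia_i\otimes v_i^{\mathrm t}\Bigr\|_{C'\otimes M_n}.
\end{equation}
The right hand side does not depend on $\tau$.

Let $g_1,\dots,g_m$ be the canonical generators of $C_r^*(\mathbb F_m)$. By \cite[Theorem B]{ht05}, there are unitaries $u_{1,n},\dots,u_{m,n}\in M_n$, for all $n\in\N$, such that $g_i\mapsto(u_{i,n})_n$ defines an embedding of $C_r^*(\mathbb F_m)$ into $\prod M_n/\bigoplus M_n$. Since $C'$ is exact, $C'\otimes(\prod M_n/\bigoplus M_n)$ is the quotient of $C'\otimes\prod M_n$ by $C'\otimes\bigoplus M_n$. So
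\[
\limsup_n\Bigl\|\sum_ia_i\otimes u_{i,n}\Bigr\|=\Bigl\|\sum_ia_i\otimes g_i\Bigr\|\leq2\sqrt m.
\]
The inequality holds for any contractions $a_i$, by \cite[Proposition 1.1]{hp}. Take for $n$ a large power of $2$, and let $v_i=u_{i,n}^{\mathrm t}$. The lemma now follows from \eqref{pairing} and \eqref{minnorm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exactE}]
Let $u,x',x,y',y$ be as in the axiom. We may assume that $u\neq0$. Since $u=2^ku_k$, the equation $u_k+t=u_k$ implies $t=0$.

Let us first show that $u_k$ is the class of a projection. Write $u_k=[h]$. By compactness, $[h]=[(h-\epsilon)_+]$ for some $\epsilon>0$. If $g\geq0$ is continuous and supported in $(0,\epsilon)$, then $[(h-\epsilon)_+]+[g(h)]\leq[h]$, and so $g(h)=0$. Thus the spectrum of $h$ misses $(0,\epsilon)$, and $u_k=[p_k]$ for a projection $p_k$. This projection is finite, by the previous paragraph. The projections $p_k$ and $p_{k+1}\oplus p_{k+1}$ are subequivalent to each other, so by finiteness they are Murray--von Neumann equivalent. It follows that the exact C*-algebra $C=p_0(B\otimes\K)p_0$ contains the CAR algebra unitally.

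Choose $a\in C$ as in Lemma \ref{realize}, and then $d$ as in Lemma \ref{symmetry} with $\eta=\frac1{40}$. Set
\[
b=a+\tfrac12d,\qquad z=[b_+],\qquad w=[b_-].
\]
Then $z+w=[|b|]\leq u$. Since $a-\frac12\leq b$ and $-a-\frac12\leq-b$, we get $x'\leq z$ and $y'\leq w$ from \eqref{parts}.

Let $\lambda$ be a functional with $\lambda(u)=1$. On the classes of elements of $C$ it is given by $d_\tau$, where $\tau$ is a normalized quasitrace on $C$. By Haagerup's theorem that normalized quasitraces on unital exact C*-algebras are traces \cite{haagerup}, $\tau$ is linear. So
\[
\tau(b^2)=\tau(a^2)+\tau(ad)+\tfrac14\geq\tfrac9{40}.
\]
Since $\|b\|\leq\frac32$, we conclude that $\lambda(z+w)\geq\frac49\tau(b^2)\geq\frac1{10}$.
\end{proof}

\subsection{A simple C*-algebra violating E}

\begin{theorem}\label{example}
There is a simple, separable, unital, stably finite C*-algebra $A$ such that $\Cu(A)$ does not satisfy \emph{E}. Consequently, $\Cu(A)$ is not isomorphic to the Cuntz semigroup of any exact C*-algebra.
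\end{theorem}

We begin with the topological obstruction. Let $Z_N$ denote the space of selfadjoint contractions in $M_N$.

\begin{lemma}\label{degree}
Let $K\geq N$. Let $b\colon Z_N\to M_K$ and $T\colon Z_N\to\Hom(\C^N,\C^K)$ be continuous, with $b(s)$ selfadjoint for all $s$. Suppose that
\begin{equation}\label{signs}
\pm\langle b(s)T(s)v,T(s)v\rangle>0\quad\text{whenever }v\neq0\text{ and }sv=\pm v.
\end{equation}
Then $\mathrm{rank}\,b(s)\leq2(K-N)$ for some $s\in Z_N$.
\end{lemma}
\begin{proof}
Let $F$ be the flag manifold of $N$-tuples $(L_1,\dots,L_N)$ of mutually orthogonal lines in $\C^N$. Let $G$ be the flag manifold of $N$-tuples $(\ell_1,\dots,\ell_N)$ of mutually orthogonal lines in $\C^K$, and write $V_j=\ell_1\oplus\dots\oplus\ell_j$. Over $F\times G$ consider the bundles
\[
\mathcal E_1=\bigoplus_{j}\Hom(L_j,V_j^\perp),\qquad\mathcal E_2=\bigoplus_{i<j}\Hom(\ell_i,\ell_j).
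\]
Their ranks are $\dim_\C G$ and $\dim_\C F$, respectively.

The inclusion $\C^N\subseteq\C^K$ induces a section of $\mathcal E_1$, which vanishes exactly where $\ell_j=L_j$ for all $j$. At such a point the tangent space of $G$ is $\bigoplus_j\Hom(\ell_j,V_j^\perp)$, and the derivative of the section along $G$ is minus the identity. So the section is transverse to zero. Its zero set is a copy of $F$, on which $\mathcal E_2$ restricts to the tangent bundle. Therefore, the Euler number of $\mathcal E=\mathcal E_1\oplus\mathcal E_2$ is $\pm\chi(F)=\pm N!$.

Let $W=F\times G\times[-1,1]^N$. To a point $(L,\ell,t)\in W$ we associate the element $s\in Z_N$ that acts as the scalar $t_j$ on $L_j$. The components $L_j\to V_j^\perp$ of $T(s)$ and the components $\ell_i\to\ell_j$ of $b(s)$ define a section $\sigma$ of $\mathcal E$ over $W$. Let $\mu_j\in\R$ be the compression of $b(s)$ to $\ell_j$. At a zero of $\sigma$ we have $T(s)L_j\subseteq V_j$ for all $j$, and the compression of $b(s)$ to $V_N$ is $\mathrm{diag}(\mu_1,\dots,\mu_N)$.

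For $j=1,\dots,N$ and $\theta\in[0,1]$, consider the section
\[
\bigl(\sigma,\ \mu_1,\dots,\mu_{j-1},\ (1-\theta)\mu_j+\theta t_j,\ t_{j+1},\dots,t_N\bigr)
\]
of $\mathcal E\oplus\R^N$. Let us show that it has no zeros on $\partial W$. Consider one of its zeros. There $t_i=0$ for $i>j$. For $i<j$ and $v\in L_i$ we have $\langle b(s)T(s)v,T(s)v\rangle=0$, so $|t_i|<1$ by \eqref{signs}. For $v\in L_j$ this inner product is a non-negative multiple of $\mu_j$. So $t_j=\pm1$ would force $\pm\mu_j>0$, which contradicts $(1-\theta)\mu_j+\theta t_j=0$. Thus the zero lies in the interior of $W$.

Running these homotopies for $j=N,N-1,\dots,1$, we see that the sections $(\sigma,\mu)$ and $(\sigma,t)$ have the same Euler number relative to $\partial W$. For $(\sigma,t)$ this is the Euler number of $\mathcal E$, which is not zero. Hence $(\sigma,\mu)$ has a zero. At that point $b(s)V_N\subseteq V_N^\perp$, and so $\mathrm{rank}\,b(s)\leq2(K-N)$.
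\end{proof}

We now construct the algebra. Simplicity is obtained by adding point evaluations of small relative size, as in \cite{goodearl} and \cite{dadarlat}.

\begin{lemma}\label{system}
There are unital separable C*-algebras
\[
A_j\subseteq\prod_{n\geq n_j}C(Z_{4^n},M_{K_{j,n}}),\qquad j=0,1,2,\dots,
\]
unital *-homomorphisms $\phi_j\colon A_j\to A_{j+1}$, and a selfadjoint contraction $a\in A_0$, with the following properties:
\begin{enumerate}[\upshape(i)]
\item $4^n\leq K_{j,n}\leq(1+\frac1{200})4^n$.
\item Each coordinate of the image of $a$ in $A_j$ has the form $s\mapsto s\oplus c$, where $c$ is a constant matrix.
\item The limit $A=\varinjlim(A_j,\phi_j)$ is simple and contains the CAR algebra unitally.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\delta_j=2^{-j}/400$. We arrange inductively that $n_j\geq j$, that $2^n$ divides $K_{j,n}$, and that $A_j$ contains a unital copy $D_j$ of $M_{2^j}$ whose elements have constant coordinates. Start with $n_0=0$ and $K_{0,n}=4^n$. Let $a$ be the element whose coordinates are $s\mapsto s$, and let $A_0=C^*(1,a)$.

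Suppose that $A_0,\dots,A_j$ have been constructed, and that a dense sequence has been chosen in each of them. Let $F_j\subseteq A_j$ consist of the images of the first $j$ terms of these sequences. Choose a finite direct sum of point evaluations $\rho_j\colon A_j\to M_r$ such that
\[
\|\rho_j(c)\|\geq\|c\|-2^{-j}\quad\text{for all }c\in F_j.
\]
Choose $n_{j+1}>n_j$ such that $\delta_j2^{n_{j+1}}\geq r$. For $n\geq n_{j+1}$, set
\[
m_n=2^n\lfloor\delta_j2^n/r\rfloor,\qquad K_{j+1,n}=K_{j,n}+rm_n.
\]
Then $\frac12\delta_j4^n\leq rm_n\leq\delta_j4^n$. Let $\Pi$ be the product of the algebras $C(Z_{4^n},M_{K_{j+1,n}})$ over $n\geq n_{j+1}$. Define $\phi_j\colon A_j\to\Pi$ and $\iota\colon M_r\to\Pi$ by
\[
\phi_j(c)=\bigl(c_n\oplus(\rho_j(c)\otimes1_{m_n})\bigr)_n,\qquad\iota(t)=\bigl(0\oplus(t\otimes1_{m_n})\bigr)_n.
\]
The coordinates of $\iota(e_{11})$ are constant projections, and their ranks $m_n$ are at least a fixed fraction of $K_{j+1,n}$. So $1=\sum_iy_i^*\iota(e_{11})y_i$ for finitely many $y_i\in\Pi$. The elements of $\phi_j(D_j)$ have constant coordinates, and $2^{j+1}$ divides every $K_{j+1,n}$. So $\phi_j(D_j)$ is contained in a unital copy $D_{j+1}\subseteq\Pi$ of $M_{2^{j+1}}$ with constant coordinates. Let $A_{j+1}$ be generated by $\phi_j(A_j)$, $\iota(M_r)$, $D_{j+1}$ and the $y_i$. This completes the construction.

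Property (ii) is clear, and (i) holds because $\sum_j\delta_j=\frac1{200}$. The algebras $D_j$ generate a unital copy of the CAR algebra in $A$.

Let us prove that $A$ is simple. If $c\in A_j$ and $\rho_j(c)\neq0$, then $\iota(1)\phi_j(c)=\iota(\rho_j(c))$ is a non-zero element of $\iota(M_r)$, and so $\phi_j(c)$ is full in $A_{j+1}$. A non-zero closed ideal of $A$ contains the non-zero image of some $c\in A_i$. By the choice of the sets $F_j$, the image of $c$ in $A_j$ is not annihilated by $\rho_j$ when $j$ is large. Hence the ideal is all of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $A$ and $a$ be as in Lemma \ref{system}. We use the same letter for an element and for its images further along the inductive system. If $\tau_k$ is a tracial state on $A_k$ for all large $k$, then the limit of $(\tau_k)$ along a free ultrafilter defines a tracial state on $A$. In particular, $A$ has a tracial state, which is faithful by simplicity. So $A$ is stably finite. Since it contains the CAR algebra unitally, $u=[1]$ is dyadic.

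Suppose that $\Cu(A)$ satisfies E. Apply the axiom to
\[
x=[a_+],\quad y=[a_-],\quad x'=[(a-\tfrac14)_+],\quad y'=[(-a-\tfrac14)_+],
\]
obtaining $z$ and $w$. Write these as the suprema of rapidly increasing sequences $(z_k)$ and $(w_k)$. The functions $\tau\mapsto d_\tau(z_k+w_k)$ are lower semicontinuous on the compact space of tracial states of $A$, and their supremum is at least $\frac1{10}$. So, for large $k$,
\[
[(a-\tfrac12)_+]\leq z_k,\qquad[(-a-\tfrac12)_+]\leq w_k,\qquad d_\tau(z_k+w_k)>\tfrac1{20}\ \text{ for all }\tau.
\]
By Lemma \ref{realize}, there is a selfadjoint contraction $b\in A$ such that $z_k\leq[(b-\frac12)_+]$ and $w_k\leq[(-b-\frac12)_+]$. The spectral measure of $|b|$ with respect to any tracial state gives mass more than $\frac1{20}$ to $(\frac12,1]$. Therefore,
\begin{equation}\label{lower}
\tau(b^2)>\tfrac1{80}\quad\text{for every tracial state }\tau\text{ on }A.
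\end{equation}

Let $f(t)=(t-\frac12)_+-(-t-\frac12)_+$. We have $(\pm a-\frac12)_+\precsim b_\pm\precsim b_\pm^3$. If $t_\pm\in A$ and $T=b_+t_++b_-t_-$, then $T^*bT=t_+^*b_+^3t_+-t_-^*b_-^3t_-$. So we can choose $T\in A$ such that
\begin{equation}\label{congruence}
\|T^*bT-f(a)\|<\tfrac12.
\end{equation}
Both \eqref{lower} and \eqref{congruence} survive small perturbations of $b$ and $T$. We may thus assume that $b$ is a selfadjoint contraction in some $A_j$, that $T\in A_j$, and, after increasing $j$, that \eqref{congruence} holds in $A_j$.

Let $k\geq j$. Fix a coordinate $n\geq n_k$ of $A_k$, and put $N=4^n$ and $K=K_{k,n}$. In this coordinate, $f(a)$ is the function $s\mapsto f(s)\oplus f(c)$. Since $f(\pm1)=\pm\frac12$, it follows from \eqref{congruence} that $b$ and the restriction of $T$ to $\C^N\subseteq\C^K$ satisfy \eqref{signs}. By Lemma \ref{degree}, there is $s\in Z_N$ such that
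\[
\mathrm{rank}\,b(s)\leq2(K-N)\leq K/100.
\]
Evaluation at $s$, followed by the normalized trace, is a tracial state $\tau_k$ on $A_k$ with $\tau_k(b^2)\leq\frac1{100}$. Passing to the limit along a free ultrafilter, we get a tracial state on $A$ that contradicts \eqref{lower}. So $\Cu(A)$ does not satisfy E. The last assertion of the theorem follows from Theorem \ref{exactE}.
\end{proof}

\section{Further remarks}

\subsection{Proper infiniteness}
A unital C*-algebra has a normalized quasitrace if and only if no matrix algebra over it is properly infinite (see \cite[Theorem 1.7]{br}). Theorem \ref{sections} turns this into a condition on representations.

\begin{proposition}
Let $A$ be a unital C*-algebra and $n\in\N$. The following are equivalent:
\begin{enumerate}[\upshape(i)]
\item $M_n(A)$ is not properly infinite.
\item There are a non-empty compact Hausdorff space $Y$ and a unital representation of $A$ on a Hilbert $C(Y)$-module $H$, with all fibres non-zero, such that every element of $H^n$ vanishes at some point.
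\end{enumerate}
\end{proposition}
\begin{proof}
Let $H$ be as in (ii). By compactness, there are $\xi_1,\dots,\xi_k\in H^n$ with no common zero. If $M_n(A)$ contained isometries $s_1,\dots,s_k$ with orthogonal ranges, then $\sum_is_i\xi_i$ would vanish nowhere. So (i) holds.

Assume (i). Apply Theorem \ref{sections} with $B=M_{2n}(A)$, $a=1$ and $b=1_n\oplus0_n$. We have $E_a=H_0^{2n}$ and $E_b=H_0^n$, where $H_0=\rho(e_{11})H_B$. Since $a\not\precsim b$, there is a closed set $Y$ on which some element of $H_0^{2n}$ is non-vanishing, while no element of $H_0^n$ is. Let $H$ be the restriction of $H_0$ to $Y$.
\end{proof}

Fields with non-zero, even infinite dimensional, fibres and no non-vanishing section were first constructed by Dixmier and Douady \cite{dd}. The proposition says that every unital C*-algebra that is not properly infinite acts on a field with non-zero fibres and no such section.

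\subsection{Sharpness}

\begin{remark}
The Hilbert cube cannot be replaced by a finite dimensional compact metric space $X$ in Theorem \ref{cube} (i). Let $A$ be a simple, unital, infinite dimensional C*-algebra acting unitally on a countably generated Hilbert $C(X)$-module $H$. For non-zero $a\in A_+$, the fibres of $\overline{aH}$ are infinite dimensional wherever those of $H$ are non-zero. By the triviality theorem of \cite{dd}, these modules are all isomorphic to $\ell^2(C_0(U))$, for one open set $U$. So the existence of non-vanishing sections cannot distinguish between non-zero elements of $A_+$.
\end{remark}

\begin{remark}
By Theorem \ref{cube} (ii), a universally quantified statement about sums and inequalities holds in the Cuntz semigroups of all separable C*-algebras as soon as it holds in $\Cu(C(Q))$. Axiom E shows that this fails for statements involving compact containment, functionals and existential quantifiers. Note also that the functionals alone do not reveal the non-exactness of the algebra in Theorem \ref{example}. Its normalized quasitraces form a metrizable Choquet simplex \cite{bh}, and every such simplex is the trace simplex of a simple unital AF algebra \cite{blackadar}.
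\end{remark}

Axiom E does not distinguish exactness from nuclearity, and we leave the following question open.

\begin{problem}
Is the Cuntz semigroup of every separable exact C*-algebra isomorphic to that of a nuclear C*-algebra?
\end{problem}

\end{document}
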